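# The exact threshold in the Iwaniec–Šverák problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct a Lipschitz map with positive Jacobian almost everywhere and outer distortion in $L^{n-1}$ that is not open. We then determine the Orlicz integrability of the outer distortion, and of the inner distortion, that forces a nonconstant $W^{1,n}$ map to be open or discrete. We also find all pairs of Lebesgue exponents for the two distortions that do so. Openness and discreteness have the same threshold in each case.

## 1. Introduction

Let $n\ge3$ and let $\Omega\subset\mathbb R^n$ be a domain. Let $\mathcal F$ be the class of nonconstant $f\in W^{1,n}_{\rm loc}(\Omega,\mathbb R^n)$ of finite distortion: $J=\det Df\ge0$ a.e., and $Df=0$ a.e. on $\{J=0\}$. The outer and inner distortions are
$$K_O=|Df|^n/J,\qquad K_I=|\operatorname{adj}Df|^n/J^{n-1},$$
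and both are set equal to $1$ where $J=0$. They satisfy $K_I\le K_O^{n-1}$ and $K_O\le K_I^{n-1}$.

### Previous results

Reshetnyak [Re] proved that $f\in\mathcal F$ is open and discrete if $K_O$ is bounded. Iwaniec and Šverák [IS] proved that $K_O\in L^1$ suffices in the plane, and conjectured that $K_O\in L^{n-1}$ suffices in general. Iwaniec and Martin [IM, Conjecture 6.5.1] conjectured that $K_I\in L^1$ suffices. The following conditions are known to be sufficient:

- $K_O\in L^p$ with $p>n-1$ (Manfredi and Villamor [MV]), and certain weaker Orlicz conditions (Björn [Bj]);
- $K_I\in L^q$ with $q>n-1$ (Rajala [R1]);
- $K_O\in L^{n-1}$ together with $K_I\in L^q$ for some $q>1$ (Rajala [R2]).

For maps assumed in advance to be quasi-light, see [HM, HK1].

Hencl and Rajala [HR] disproved the discreteness half of the conjectures, using a Lipschitz map with $K_O\in L^{n-1}$ that collapses a segment. To my knowledge, three questions remained open: the openness half, the endpoint $K_I\in L^{n-1}$, and the exact Orlicz thresholds. We settle all three.

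### New results

Call $f:B^n\to\mathbb R^n$ a *counterexample* if it is Lipschitz, $J>0$ a.e., $f^{-1}(0)$ is a diameter of $B^n$, and $f(B^n)$ is not a neighbourhood of $0$. Such a map belongs to $\mathcal F$ and is neither discrete nor open.

**Theorem 1.** *For every $n\ge3$ there is a counterexample with $K_O\in L^{n-1}(B^n)$. Thus the Iwaniec–Šverák conjecture also fails for openness.*

A *gauge* is a nondecreasing function $\chi:[1,\infty)\to[1,\infty)$ such that $\chi(1)=1$ and $\chi(x)/x^\gamma$ is nonincreasing for some $\gamma<n-1$. Put $\ell(x)=\log(e+x)$ and
$$\Phi_O(K)=K^{n-1}\ell(K)^{n-2}\chi(\ell(\ell(K))),\qquad \Phi_I(K)=K^{n-1}\chi(\ell(K)).$$

**Theorem 2.** *Let $\chi$ be a gauge.*

*(a) If $\int_1^\infty\chi(x)x^{1-n}dx=\infty$, then every $f\in\mathcal F$ with $\Phi_O(K_O)\in L^1_{\rm loc}$ or $\Phi_I(K_I)\in L^1_{\rm loc}$ is open and discrete.*

*(b) If the integral converges, there is a counterexample with $\Phi_O(K_O)\in L^1$, and there is one with $\Phi_I(K_I)\in L^1$.*

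In particular, each of the conditions
$$K_O^{n-1}\,\ell(K_O)^{n-2}\,\ell(\ell(K_O))^{a}\in L^1_{\rm loc},\qquad K_I^{n-1}\,\ell(K_I)^a\in L^1_{\rm loc}$$
forces openness, or discreteness, if and only if $a\ge n-2$. Theorem 1 follows from (b) with $\chi=1$.

**Theorem 3.** *Let $0<p,q<\infty$. If*
$$\max(p,q)>n-1\qquad\text{or}\qquad \frac1p+\frac1q<\frac n{n-1},$$
*then every $f\in\mathcal F$ with $K_O\in L^p_{\rm loc}$ and $K_I\in L^q_{\rm loc}$ is open and discrete. Otherwise there is a counterexample with $K_O\in L^p$ and $K_I\in L^q$.*

We treat three cases together, writing $\Psi$ for the function whose integrability is at issue:
$$\text{(O) }\Psi=\Phi_O(K_O),\qquad\text{(I) }\Psi=\Phi_I(K_I),\qquad\text{(M) }\Psi=K_O^p+K_I^q.$$

For sufficiency, we show that a nontrivial connected set in $f^{-1}(0)$ forces the mean multiplicity over $|y|=e^{-t}$ to grow at least like a power of $t$. An iteration on spheres shows that the hypotheses forbid such growth. The $\log\log$ estimate comes from [MV], and the link between multiplicity and discreteness goes back to [HM, R2].

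The examples, like that of [HR], collapse a segment. They use two further devices: a deformation of Lattès-type maps (compare [Ma]), and a surgery that creates omitted values.

Constants in $\lesssim$ and $\approx$ never depend on the running indices or variables.

## 2. Multiplicity near a nontrivial fibre

We use these standard facts about $f\in\mathcal F$; see [HK2, IM]. The map is continuous and satisfies Lusin's condition (N), so the area and degree formulas hold. For $C^1$ vector fields $\mathbf V$ one has, in distributions,
$$\operatorname{div}\big(\operatorname{adj}Df\ \mathbf V(f)\big)=(\operatorname{div}\mathbf V)(f)\,J.\tag{1}$$

Moreover, $\deg(y,f,U)>0$ whenever $U\Subset\Omega$ is a domain and $y\in f(U)\setminus f(\partial U)$. Otherwise $J$, and hence $Df$, would vanish a.e. near $U\cap f^{-1}(y)$, making that nonempty set both open and compact. By the Titus–Young theorem [TY], a continuous map with this degree property is open and discrete if its fibres are totally disconnected.

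In this section $f\in\mathcal F$ and $K_I\in L^1_{\rm loc}$. We write $u=\log(1/|f|)$.

**Lemma 4.** *Let $\phi\ge0$ be Lipschitz with compact support in $\Omega$, and put $w(y)=\big(\sum_{f(x)=y}\phi(x)^n\big)^{1/n}$. Then $w\in W^{1,n}(\mathbb R^n)$, and for Borel sets $E$,*
$$\int_E|\nabla w|^n\le\int_{f^{-1}(E)}|\nabla\phi|^nK_I .$$

*Proof.* Test (1) with $\phi^n$ and use the area formula. This shows that $w^n\in W^{1,1}$, with
$$\nabla(w^n)(y)=\sum_{f(x)=y}n\phi^{n-1}Df^{-T}\nabla\phi .$$
By Hölder's inequality, $|\nabla(w^n)|\le nw^{n-1}\big(\sum|Df^{-1}|^n|\nabla\phi|^n\big)^{1/n}$. Apply the chain rule to $(w^n+\varepsilon)^{1/n}$, let $\varepsilon\to0$, and use $|Df^{-1}|^nJ=K_I$. ∎

If $|f|<1/e$ on the support of $\phi$, Hardy's inequality for $t\mapsto w(e^{-t}\xi)$, $|\xi|=1$, gives
$$\int_{\{f\ne0\}}\frac{\phi^nJ}{|f|^nu^n}\lesssim\int|\nabla\phi|^nK_I.\tag{2}$$

It follows that $f^{-1}(0)$ is a null set. Indeed, $K_O^{1/(n-1)}\le K_I$. So by (2) and Hölder's inequality, the gradients of $\min(\log u,j)$ are bounded in $L^1$, uniformly in $j$, on a small ball around any zero of $f$. By Poincaré's inequality, either $f\equiv0$ or $f\neq0$ a.e. on that ball. Since $\Omega$ is connected and $f$ is nonconstant, the second alternative always holds.

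**Standing assumption for §§2–3.** Some fibre of $f$ is not totally disconnected.

After translations, we can choose $r_0$ so that $\overline B_{2r_0}\subset\Omega$, $|f|<1/e$ on this ball, and every sphere $S_r=\partial B_r$ with $r\le r_0$ contains a zero of $f$. Choose a ball $B(x_0,2d)\subset B_{r_0}\setminus\{0\}$ on which $u$ is bounded. Put $I=(|x_0|,|x_0|+d)$ and, for $k\ge0$,
$$T_k=2^k,\qquad A_k=B_{r_0}\cap\{T_k\le u<T_{k+1}\},\qquad \nu_k(r)=T_k^{-n}\int_{A_k\cap B_r}\frac J{|f|^n}.$$
The functions $\nu_k$ are nondecreasing and absolutely continuous. Fix $k_0\ge1$ large, so that in particular $u<T_{k_0}$ on $B(x_0,2d)$.

**Lemma 5.** *For $k\ge k_0$ and a.e. $r\in I$ we have $\nu_k(r)\lesssim1$ and*
$$T_k^{1/(n-1)}\lesssim T_k^{n-1}\nu_k(r)\le\sum_{j=0}^kT_j^{n-1}\,\nu_j'(r)^{\frac{n-1}n}\Big(\int_{A_j\cap S_r}K_I\Big)^{1/n}.\tag{3}$$

*Proof.* The bound $\nu_k\lesssim1$ follows from (2).

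For the right inequality in (3), apply (1) to
$$\mathbf V(y)=\min\big\{T_k,\ (2T_k+\log|y|)_+\big\}\,\frac{y}{|y|^n}.$$
This is justified by mollifying the radial factor. The divergence of $\mathbf V$ is $|y|^{-n}$ on $\{e^{-2T_k}<|y|<e^{-T_k}\}$ and zero elsewhere. Hence, for a.e. $r$,
$$T_k^n\nu_k(r)\le T_k\sum_{j\le k}\int_{A_j\cap S_r}\frac{|\operatorname{adj}Df|}{|f|^{n-1}}.$$
Now use $|\operatorname{adj}Df|=K_I^{1/n}J^{(n-1)/n}$ and Hölder's inequality.

For the left inequality, divide $\{|x_0|-d<|x|<|x_0|\}$ into $m$ shells of equal width. Fix one shell. Let $0\le\phi\le1$ be supported in it, with $|\nabla\phi|\lesssim m$ and $\phi=1$ on its open middle third $U$. Define $w$ as in Lemma 4. The set $U$ is connected, so $|f|(U)\supset[0,e^{-T_k}]$.

Let $Z$ be the set of $\varrho\in(0,e^{-T_k})$ such that $w<1$ a.e. on $\{|y|=\varrho\}$. We claim that $|Z|=0$. Since $w\ge1$ on $f(U)$, the set $f(U)\cap\{|y|\in Z\}$ is null. Thus $J=0$, and so $Df=0$, a.e. on $U\cap\{|f|\in Z\}$. By the chain rule, the Sobolev function $x\mapsto\big|Z\cap[0,|f(x)|]\big|$ has zero gradient in $U$. It is therefore constant, which proves the claim.

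Morrey's inequality on $(n-1)$-spheres now gives, for a.e. $\varrho<e^{-T_k}$,
$$1\lesssim\int_{|y|=\varrho}\big(\varrho^{1-n}w^n+\varrho|\nabla w|^n\big).$$
Integrate against $d\varrho/\varrho$ over $(e^{-2T_k},e^{-T_k})$, apply Lemma 4 and the area formula, and sum over the shells:
$$mT_k\lesssim T_k^n\nu_k(r)+m^n\int_{B_{r_0}}K_I.$$
Take $m=\lfloor cT_k^{1/(n-1)}\rfloor$ with $c$ small, and absorb the last term. ∎

## 3. The sufficient conditions

We prove Theorem 2(a) and the positive part of Theorem 3 by contradicting the standing assumption.

In Theorem 3, the case $\max(p,q)>n-1$ follows from Theorem 2(a) with $\chi(x)=x^{n-2}$. In the remaining case $p,q>1$, and after decreasing $p$ slightly we have
$$1<p<n-1,\qquad \frac1p-\frac1{n-1}<1-\frac1q.\tag{4}$$
So in case (M) we assume (4), and we put $\chi(x)=x^{n-2}$. In all three cases $\Psi$ and $K_I$ are locally integrable, and $\sum_k\chi(k)k^{1-n}=\infty$.

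Set $g(a)=\chi(\ell(1/a))^{1/(n-1)}$ for $a>0$. This function is nonincreasing and at least $1$. Since $\chi(\lambda x)\le\lambda^{n-1}\chi(x)$ for $\lambda\geq 1$,
$$g(a)\le(1+\log Z)\,g(Za)\qquad(Z\ge1).\tag{5}$$
In particular $ag(a)$ is nondecreasing.

### 3.1. Estimates on spheres

**Lemma 6.** *There are $s\in[1,n-1]$, a set $I'\subset I$ of positive measure, and measurable functions $a_k>0$ and $e_k,\beta_k\ge0$ on $I'$ such that, uniformly on $I'$,*
$$\int_{A_k\cap S_r}K_I\le e_k\lesssim1,\qquad \sum_k\beta_k^{n-1}\lesssim1,$$
*and, for $k\ge k_0$,*
$$a_{k+1}\lesssim(\nu_k')^{s/n}e_k^{1-s/n},\tag{6}$$
$$e_k\lesssim a_k\big(\beta_k/g(a_k)\big)^s.\tag{7}$$

*Proof.* Let $V_k(r)=\mathcal H^{n-1}(S_r\cap\{u\ge T_k\})$. It is positive because $S_r$ contains a zero of $f$. For a small $\varepsilon\in(0,\frac12)$, put
$$b_k=\int_{A_k\cap S_r}\big(\Psi+V_k^{\varepsilon-1}\big),\qquad \beta_k=b_k^{1/(n-1)}.$$
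Since $\sum_k(V_k-V_{k+1})V_k^{\varepsilon-1}\le V_0^\varepsilon/\varepsilon$, the sum $\sum b_k$ is finite a.e. Choose $I'$ on which it is bounded.

For $k\ge k_0$, the function $h=\min\{1,(u/T_k-1)_+\}$ vanishes on a cap of $S_r$ of fixed size, and equals $1$ on a set of measure $V_{k+1}$. The Sobolev inequality ($s<n-1$) and the Trudinger inequality ($s=n-1$) on $S_r$ give, for a.e. $r$,
$$\int_{S_r}|\nabla h|^s\gtrsim\begin{cases}V_{k+1}^{1-s/(n-1)},&1\le s<n-1,\\ \ell(1/V_{k+1})^{2-n},&s=n-1.\end{cases}\tag{8}$$
Since $|\nabla h|\le\mathbf 1_{A_k}(K_OJ)^{1/n}/(T_k|f|)$, Hölder's inequality gives
$$\int_{S_r}|\nabla h|^s\le(\nu_k')^{s/n}\Big(\int_{A_k\cap S_r}K_O^{s/(n-s)}\Big)^{1-s/n}.\tag{9}$$

*Case (O).* Take $s=n-1$, $a_k=\ell(1/V_k)^{2-n}$ and $e_k=\int_{A_k\cap S_r}K_O^{n-1}$. Then (8) and (9) give (6). Considering $K_O\ge V_k^{-1/(4n)}$ and $K_O<V_k^{-1/(4n)}$ separately, we find
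$$K_O^{n-1}g(a_k)^{n-1}/a_k\lesssim\Psi+V_k^{\varepsilon-1}.$$
Integration gives (7).

*Case (I).* Take $s=1$, $a_k=V_k^{(n-2)/(n-1)}$ and $e_k=\int_{A_k\cap S_r}K_I$. Then (6) follows because $K_O^{1/(n-1)}\le K_I$. As above, $K_I^{n-1}g(a_k)^{n-1}\lesssim\Psi+V_k^{\varepsilon-1}$. Hence
$$e_k\le a_k\Big(\int_{A_k\cap S_r}K_I^{n-1}\Big)^{1/(n-1)}\lesssim a_k\beta_k/g(a_k).$$

*Case (M).* By (4), we may choose $\varepsilon$ so that $\alpha=(1-\varepsilon)(1-1/q)$ exceeds $1/p-1/(n-1)$. Take $s=np/(p+1)\in(1,n-1)$. Then
$$\kappa:=1-\frac s{n-1}+\alpha\Big(1-\frac sn\Big)<\alpha .$$
Put $a_k=V_k^\kappa$ and $e_k=b_kV_k^\alpha$. Since $\mathcal H^{n-1}(A_k\cap S_r)\le b_kV_k^{1-\varepsilon}$, Hölder's inequality gives $\int_{A_k\cap S_r}K_I\le e_k$. By (8) and (9),
$$V_{k+1}^{1-s/(n-1)}\lesssim(\nu_k')^{s/n}b_k^{1-s/n}.$$
Multiplying by $V_{k+1}^{\alpha(1-s/n)}\le V_k^{\alpha(1-s/n)}$ gives (6). Finally, (7) holds because $b_k\lesssim\beta_k^s$ and $V_k^{\alpha-\kappa}\lesssim g(a_k)^{-s}$. ∎

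Shrink $I'$ so that $\nu_0',\dots,\nu_{k_0}'$ are bounded on it.

### 3.2. The iteration

Put $X_k=k/\chi(k)^{1/(n-1)}$. Then $1\le X_k\le X_{k+1}\le2X_k$ and $\sum X_k^{1-n}=\infty$. For $k\geq k_0$, define
$$Y_k=\frac{\nu_k'}{X_k\,\nu_k\,g(\nu_k)}.$$
By Lemma 5, $T_k^{1-n}\lesssim\nu_k\lesssim1$ on $I$. Also $\chi(x)\ge(x/k)^\gamma\chi(k)$ for $x\le k$. Therefore
$$\int_IY_k\,dr\le\frac1{X_k}\int_{cT_k^{1-n}}^C\frac{da}{ag(a)}\lesssim\frac1{X_k}\Big(1+\int_1^k\chi(x)^{-1/(n-1)}dx\Big)\lesssim1.\tag{10}$$

On $I'$ define
$$P_k=1+\sum_{j\le k}T_j^{n-1}(\nu_j')^{\frac{n-1}n}e_j^{1/n},\qquad \mu_k=T_k^{1-n}P_k,\qquad G_k=X_kg(\mu_k)\ge1.$$
The function $P_{k_0}$ is bounded. By (3),
$$P_k\gtrsim2^{k/(n-1)}\qquad\text{and}\qquad\nu_k\le\mu_k.\tag{11}$$
Since $\mu_{k-1}\le2^{n-1}\mu_k$, (5) gives $G_k\lesssim G_{k-1}$. For $k>k_0$, put
$$\epsilon_k=e_kG_{k-1}^{n-1}/\mu_{k-1}.$$
Each $\epsilon_k$ is a bounded function on $I'$, and
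$$\nu_k'\le Y_k\mu_kG_k,\qquad e_k\lesssim\epsilon_k\mu_{k-1}G_k^{1-n}.\tag{12}$$

We draw two consequences from (12). First,
$$P_k-P_{k-1}\lesssim(Y_kP_k)^{\frac{n-1}n}(\epsilon_kP_{k-1})^{1/n},$$
and so
$$(P_k/P_{k-1})^{1/n}\le1+CY_k^{\frac{n-1}n}\epsilon_k^{1/n}.\tag{13}$$

Second, let $Z_k=\big((1+Y_k)(1+\epsilon_k)\big)^{(n-1)/n}$. Both $s/n$ and $1-s/n$ are at most $(n-1)/n$, so (6) and (12) give
$$a_{k+1}\lesssim Z_k\mu_kG_k^{s+1-n}\le Z_k\mu_k.$$
By (5), $g(\mu_k)\lesssim(1+\log Z_k)g(a_{k+1})$. Inserting these bounds into (7) yields
$$e_{k+1}\lesssim Z_k(1+\log Z_k)^s\,\mu_kG_k^{1-n}(X_k\beta_{k+1})^s.$$
With $\theta=1-n^{-2}$, this implies
$$\epsilon_{k+1}\lesssim(X_k\beta_{k+1})^s(1+Y_k)^\theta(1+\epsilon_k)^\theta.\tag{14}$$

Let $\mathbb E_m$ denote the average over $(k,r)\in\{k_0+1,\dots,m\}\times I'$, and put $\delta_m=\mathbb E_m(X_k\beta_{k+1})$. The sequence $\int_{I'}\beta_k$ is $(n-1)$-summable. By Hardy's inequality for sequences, so is $\delta_m/X_m$. Since $\sum X_m^{1-n}=\infty$, we have $\delta_m\to0$ along a subsequence.

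Let $\sigma=n^{-3}$, so that $\sigma s+\sigma\theta+\theta\le1$. By (10), (14) and Hölder's inequality,
$$\mathbb E_m\epsilon_k^\sigma\lesssim\frac1{m-k_0}+\delta_m^{\sigma s}\big(1+\mathbb E_m\epsilon_k^\sigma\big)^\theta .$$
Hence $\mathbb E_m\epsilon_k^\sigma\to0$ along the subsequence. Using (13) and $\log(1+x)\lesssim x^\sigma$, we get
$$\mathbb E_m\log\frac{P_k}{P_{k-1}}\lesssim(\mathbb E_mY_k^\sigma)^{\frac{n-1}n}(\mathbb E_m\epsilon_k^\sigma)^{1/n}\longrightarrow0 .$$
But the left side telescopes, and by (11) its lower limit is at least $(\log2)/(n-1)$.

This contradiction shows that all fibres of $f$ are totally disconnected. Hence $f$ is open and discrete. ∎

## 4. The counterexamples

In cases (O) and (I), we now assume $\int_1^\infty\chi(x)x^{1-n}dx<\infty$.

For Theorem 3 it suffices, after increasing $p$ and $q$, to treat the arc $1/p+1/q=n/(n-1)$ with $1\le p,q\le n-1$. Its endpoints are covered by cases (O) and (I) with $\chi=1$. So in case (M) we take $(p,q)$ in the open arc, and define $b=(n-2)p/(n-1-p)>1$. Then
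$$p(b+n-2)=q\big((n-1)b-(n-2)\big)=(n-1)b.\tag{15}$$

The *metric* of a map will mean the pullback of the target metric, which is defined a.e. If the singular values are $\lambda_i$, then $K_O=\lambda_{\max}^n/\prod\lambda_i$ and $K_I=\prod\lambda_i/\lambda_{\min}^n$.

### 4.1. A family of branched coverings

Let $\Sigma^d$ be the quotient of $\mathbb R^d$ by the maps $(x_i)\mapsto(\pm x_i+2k_i)$, $k_i\in\mathbb Z$, with an even number of minus signs. It is an oriented polyhedral sphere, made of two unit cubes glued along their boundaries. Reflection in any coordinate induces the involution $\omega\mapsto\bar\omega$ that swaps the cubes.

Write $\Sigma=\Sigma^{n-2}$ and $\Sigma'=\Sigma^{n-1}$, and identify them with unit spheres by fixed bi-Lipschitz maps. Define
$$\pi:\mathbb R\times\Sigma\to\Sigma',\qquad\pi(s,[x])=[s,x].$$
This is the quotient map for the identifications $(s,\omega)\sim(s+2,\omega)\sim(-s,\bar\omega)$. Off a set of codimension two, it is an orientation-preserving local isometry.

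**Lemma 7.** *There are maps $\psi_M:\mathbb R\times\Sigma\to\Sigma'$, $M\ge1$, jointly locally Lipschitz in $(M,N,\omega)$, with $\psi_1=\pi$ and $|\partial_M\psi_M|\lesssim1$. Each $\psi_M$ has positive Jacobian a.e., and its metric is*
$$\approx M^{4-2n}dN^2+M^2d\omega^2 .$$

*Proof.* Doubling the $i$th coordinate induces a map $\Lambda_i:\Sigma'\to\Sigma'$. The composition $\Lambda=\Lambda_1\cdots\Lambda_{n-1}$ is a.e. a local similarity of ratio $2$.

For $i\ge2$, the map $O_i:(x_1,x_i)\mapsto(x_i,1-x_1)$ induces a quarter turn of both cubes, and $O_i^{-1}\Lambda_1O_i=\Lambda_i$. Identify the cube radially with a round ball, and rotate both copies through the same angle. This gives an isotopy $O_{i,\theta}$, $0\le\theta\le1$, from the identity to $O_i$. Both it and its inverse are jointly Lipschitz. Put
$$H_\theta=\Lambda_1\circ(O_{2,\theta}^{-1}\Lambda_1O_{2,\theta})\circ\cdots\circ(O_{n-1,\theta}^{-1}\Lambda_1O_{n-1,\theta}).$$
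This is a Lipschitz homotopy from $\Lambda_1^{n-1}$ to $\Lambda$. Almost everywhere, each $H_\theta$ has positive Jacobian and singular values $\approx1$.

For $M=2^{k+\theta}$ with $k\geq0$ an integer, define
$$\psi_M(N,\omega)=\Lambda^kH_\theta\,\pi\big(2^{-(n-1)(k+1)}N,\omega\big).$$
Since $\Lambda_1\pi(s,\omega)=\pi(2s,\omega)$, the definitions agree when $M$ is a power of $2$, and $\psi_1=\pi$. The estimates follow by composition. ∎

### 4.2. Collapsing a segment

Fix a small $\delta>0$, depending on $n$ and, in case (M), on $b$. Then fix a large $t_0$. Let $t_1,t_2,\dots$ satisfy $t_j\ge t_{j-1}^2$. This sequence will be chosen at the end, and no constant depends on it. In exponents of the form $C\delta$, the constant $C$ depends only on $n$.

Choose a piecewise linear function $\Theta$ with $\Theta(t)\approx t$, $0\le\Theta'\le3$, and $\Theta=t_j$ on $[t_j/2,2t_j]$ for $j\ge1$. For $t>t_0$ and $\delta<z<2\delta$, put
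$$N=\Theta(t)^{1+(n-2)z},\qquad M_0=(N/t)^{1/(n-2)}\approx t^z,$$
$$M=\min\Big\{M_0,\ \max\big(1,\min_{j\ge1}|t-t_j|\big)\Big\}.$$
Thus $M=M_0$ outside the *necks* $\{|t-t_j|<M_0\}$, and $M=1$ in the *slabs* $\{|t-t_j|<1\}$. Define
$$F(t,z,\omega)=\big(t,\psi_M(N,\omega)\big)\in\mathbb R\times\Sigma'.$$

First use $(t,N,\omega)$ as coordinates. The chain rule applies a.e., because off a closed null set either $M$ is locally constant or $(t,N)\mapsto(M,N)$ is a local diffeomorphism. We have $|\partial_tM|\lesssim1$ and $M^{n-2}|\partial_NM|\lesssim M_0/t$, and the last quantity is small when $t_0$ is large.

So, in the coframe $(dt,M^{2-n}dN,Md\omega)$, the differential of $F$ is bounded and block triangular. Its diagonal blocks are $1$ and a small perturbation of $D\psi_M$. Hence $F$ has positive Jacobian and metric $\approx dt^2+M^{4-2n}dN^2+M^2d\omega^2$.

Wherever $\Theta'\ne0$ we have $M=M_0$, so $M^{2-n}|\partial_tN|\lesssim1$ everywhere. In the coordinates $(t,z,\omega)$, the metric of $F$ is therefore
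$$\approx dt^2+L^2dz^2+M^2d\omega^2,\qquad L=NM^{2-n}\log t.\tag{16}$$

We now place these coordinates in $\mathbb R^n$. Let
$$R(\tau)=e^{-\tau}\ \text{ in (O)},\qquad R(\tau)=\frac1{\tau\log\tau}\ \text{ in (I)},\qquad R(\tau)=\tau^{-b}\ \text{ in (M)}.$$
Put $\tau=t^{1-z}$, $\tau_j=t_j^{1-z}$ and $\rho_j=R(\tau_j)$. Let $\eta$ equal $1$ on $(-\infty,-1]$ and $0$ on $[1,\infty)$, and be linear in between. Set
$$\rho(t,z)=R(\tau)+\sum_{j\ge1}\rho_j\,\eta(t-t_j).$$
Then $\rho\approx R(\tau)$ and $|\rho_z|\lesssim1$. Also $-\rho_t\approx|R'(\tau)|/M_0$ outside the slabs, and $-\rho_t\approx\rho_j$ in the $j$th slab.

The formula $x=(\rho\omega,z)$ parametrizes a neighbourhood of the segment $\{0\}\times(\delta,2\delta)$, with the segment removed. The Euclidean metric is $\approx\rho_t^2dt^2+dz^2+\rho^2d\omega^2$. As a function of $x$, the map $F$ thus has singular values comparable to
$$L,\qquad M/\rho\ \ (n-2\text{ times}),\qquad 1/|\rho_t|.\tag{17}$$

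Let $f=E\circ F$, where $E(t,\xi)=e^{-t}\xi$. Composing $E$ with a reflection if necessary, we have $J>0$ a.e. The distortions of $f$ and $F$ are comparable.

### 4.3. The distortion of this map

For fixed $z$, the *cost* of a set is the integral of $\Psi$ over its horizontal section. All estimates below are uniform in $z$.

*Outside the necks*, $L=t\log t$. So the values (17) are comparable to $M_0$ times
$$\tau\log\tau\ \lesssim\ 1/R(\tau)\ \ (n-2\text{ times})\ \lesssim\ 1/|R'(\tau)|.\tag{18}$$
Hence $K_O\approx k_O(\tau)$ and $K_I\approx k_I(\tau)$, where
$$k_O=\frac{R^{n-2}}{|R'|^{n-1}\tau\log\tau},\qquad k_I=\frac1{R^{n-2}|R'|(\tau\log\tau)^{n-1}}.$$
Explicitly:

- in (O), $k_O=e^\tau/(\tau\log\tau)$;
- in (I), $k_I\approx\tau$;
- in (M), $k_O\approx\tau^{b+n-2}/\log\tau$ and $k_I\approx\tau^{(n-1)b-(n-2)}/\log^{n-1}\tau$.

The area element is $\approx R^{n-2}|R'|\,d\tau\,d\omega$. Using (15) in case (M), the cost outside the necks is $\lesssim\int^\infty c(\tau)\,d\tau$, where
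$$c(\tau)=\frac{\chi(\log\tau)}{\tau\log^{n-1}\tau}\ \text{ in (O) and (I)},\qquad c(\tau)=\frac1{\tau\log^p\tau}\ \text{ in (M)}.$$
This integral is finite, and $\tau c(\tau)\to0$.

*In the $j$th neck, outside the slab*, we have $|\tau-\tau_j|\lesssim1$. The singular values differ from $M_0$ times (18) by factors $\lesssim\tau_j^{C\delta}$. So the cost is $\lesssim\tau_j^{C\delta}c(\tau_j)\lesssim\tau_j^{C\delta-1}$.

*In the $j$th slab*, the same bound holds. In case (O) the argument is unchanged, since $|R'|=R$. In cases (I) and (M), up to factors $\tau_j^{C\delta}$, the largest value in (18) is divided by $\tau_j$ and the area is multiplied by $\tau_j$. This divides $K_O$ by $\tau_j^{n-1}$ and $K_I$ by $\tau_j$. Since $\Phi_I(K)/K$, $K^{p-1}$ and $K^{q-1}$ are nondecreasing, this compensates for the larger area.

Thus the cost of the whole $j$th neck tends to $0$ as $t_j\to\infty$.

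### 4.4. Creating an omitted value in each slab

Consider the embedded cube
$$D=[-\tfrac14,\tfrac14]\times\big([-\tfrac14,\tfrac14]\times[\tfrac14,\tfrac34]^{n-3}\big)\subset\mathbb R\times\Sigma .$$
It is invariant under $\omega\mapsto\bar\omega$. Put $Q(s,(t,\omega))=(t,\pi(s,\omega))$ and $W=Q(\mathbb R\times D)$. Then $Q^{-1}(W)=\mathbb R\times D$.

The set $W$ is the product of a cube with the quotient of $\mathbb R\times[-\frac14,\frac14]$ by $(s,x)\sim(s+2,x)\sim(-s,-x)$. This quotient is an annulus with one boundary circle folded onto a segment, so it is a disc. Hence $W$ is a piecewise linear (PL) ball, with boundary $Q(\mathbb R\times\partial D)$.

Both $\Sigma$ and $\partial D$ are doubles of PL $(n-2)$-balls, whose halves are exchanged by the involution. Choose a PL homeomorphism $h_D:\Sigma\to\partial D$ commuting with the involutions. Then
$$h_W(\pi(s,\zeta))=Q(s,h_D(\zeta))\tag{19}$$
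defines a PL homeomorphism $h_W:\Sigma'\to\partial W$. By coning, extend these maps to bi-Lipschitz homeomorphisms $h_D:\overline B^{n-1}\to D$ and $h_W:\overline B^n\to W$.

The PL embedding $\pi(\frac12,\cdot)$ divides $\Sigma'$ into the PL balls $\pi([0,\frac12]\times\Sigma)$ and $\pi([\frac12,1]\times\Sigma)$. Define $\hat\pi:[0,\infty)\times\Sigma\to\Sigma'$ as follows. For $s\ge\frac12$ it equals $\pi$. For $s\le\frac12$ it is the conical extension of $\pi(\frac12,\cdot)$ onto the first ball. Then $\hat\pi(0,\cdot)$ is constant, and $\hat\pi$ has positive Jacobian a.e. and metric $\approx ds^2+\min(s,1)^2d\zeta^2$.

The $j$th *tube* is the set $\{(t-t_j,\omega)\in D\}$. On it, $N=t_j^{1+(n-2)z}$ depends only on $z$, and $N'(z)\approx L\approx N\log N$. Let $r_*=0$ in case (O), and $r_*=R(N)$ otherwise. Then $r_*\le\rho_j/4$. For $0\le s\le N$, put
$$r(s,z)=(\rho_j-2r_*)\frac{e^s-1}{e^N-1}+r_*\Big(\min(s,1)+\frac sN\Big).$$
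This increases from $0$ to $\rho_j$. Introduce coordinates $(s,z,\zeta)$ in the tube by $(t-t_j,\omega)=h_D(r\zeta/\rho_j)$, and **redefine** $F$ there by
$$F=\mathsf T_j\,h_W\big(e^{s-N}\hat\pi(s,\zeta)\big),\tag{20}$$
where $\mathsf T_j$ adds $t_j$ to the first coordinate. We keep the notation $f=E\circ F$.

By (19), the old and new maps agree on the lateral boundary $s=N$. The new map is locally Lipschitz, and its Jacobian has constant sign because $N'>0$. Near a generic point of the lateral boundary, both maps are homeomorphisms from the inner side of the tube to the inner side of $\mathsf T_jW$, with the same boundary values. So they have the same orientation, and still $J>0$ a.e.

Only points of the $j$th tube are mapped into $\mathsf T_jW$, and the argument of $h_W$ in (20) never vanishes. Therefore **$f$ omits the points $y_j=E(\mathsf T_jh_W(0))$, and $y_j\to0$.**

### 4.5. The cost of the tubes

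Put $\varrho=\rho_je^{s-N}$. From the definition of $r$,
$$r\approx\min(s,1)(\varrho+r_*),\qquad \varrho+r_*/N\lesssim r_s\lesssim\varrho+r_*,\qquad |r_z|\lesssim1+Lr_s .$$
Since $|\partial_z\rho_j|\lesssim1$, the Euclidean metric in the tube is $\approx dr^2+dz^2+r^2d\zeta^2$. The metric of (20) is
$$\approx e^{2(s-N)}\big(ds^2+L^2dz^2+\min(s,1)^2d\zeta^2\big).$$

Write $r_z=\lambda r_s+O(1)$ with $|\lambda|\lesssim L$, and put $\vartheta=ds+\lambda\,dz$. Then
$$dr^2+dz^2\approx r_s^2\vartheta^2+dz^2,\qquad ds^2+L^2dz^2\approx\vartheta^2+L^2dz^2.$$
So the singular values of $F$ are comparable to $e^{s-N}$ times
$$L,\qquad 1/(\varrho+r_*)\ \ (n-2\text{ times}),\qquad 1/r_s.\tag{21}$$
Where $\varrho\ge r_*$, the last $n-1$ values are $\approx1/\varrho$, and the area element is $\lesssim\varrho^{n-1}ds\,d\zeta$.

*Case (O).* Here $r_*=0$ and $\varrho L\le1$. Thus $K_O\approx1/(\varrho L)$ and $\ell(K_O)\lesssim N$. The cost of the tube is
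$$\lesssim N\cdot L^{1-n}N^{n-2}\chi(\log N)\approx Nc(N).$$

*Cases (I) and (M), where $\varrho<r_*$.* This part has area $\lesssim R(N)^{n-1}$, and
$$L\approx N\log N\lesssim1/R(N)\lesssim1/r_s\lesssim1/|R'(N)|.$$
Comparing with (18), we get $K_O\lesssim k_O(N)$ and $K_I\lesssim k_I(N)$. Since $R(N)\approx N|R'(N)|$, the cost is again $\lesssim Nc(N)$.

*Case (I), where $\varrho\ge r_*$.* Here $\varrho L\gtrsim1$, so $K_I\approx\varrho L\lesssim\tau_j^{C\delta}$. The area is $\lesssim\tau_j^{1-n}$, so the cost is $\lesssim\tau_j^{C\delta+1-n}$.

*Case (M), where $\varrho\ge r_*$.* Here $\varrho L\lesssim\tau_j^{1-b+C\delta}\le1$. So $K_O\approx(\varrho L)^{-1}$ and $K_I\approx(\varrho L)^{1-n}$. Since $p<n-1$ and $q>1$, integration against $\varrho^{n-2}d\varrho$ bounds the cost by a constant times
$$L^{-p}+r_*^{n-1}(r_*L)^{-(n-1)q}\lesssim L^{-p}+Nc(N).$$
The last step uses $(r_*L)^{1-n}\lesssim k_I(N)$.

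### 4.6. Conclusion

The costs of the $j$th neck and the $j$th tube are bounded by a quantity that depends only on $t_j$ and tends to $0$ as $t_j\to\infty$. Choose the $t_j$ so that these bounds are summable. Integrating in $z$ gives $\Psi\in L^1$.

Outside the tubes, (17) gives $|Df|\lesssim e^{-t}t^Ce^{\tau}\lesssim1$, because $\tau\le t^{1-\delta}$. In the $j$th tube, (21) gives $|Df|\lesssim e^{-t_j}(L+1/\rho_j)\lesssim1$. Also $|f|\approx e^{-t}$, so $f$ extends continuously by $0$ to the segment and has no other zeros.

Restrict $f$ to a small ball centred on the segment, and rescale. The resulting map is Lipschitz, has $J>0$ a.e., vanishes exactly on a diameter, and omits the points $y_j\to0$. It is a counterexample with $\Psi\in L^1$. This completes the proofs of Theorems 1, 2 and 3. ∎
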